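# Singly periodic minimal planar domains with two limit ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2005, Pérez, Rodríguez and Traizet proved that the embedded doubly periodic minimal tori with parallel ends are the examples of Karcher, Meeks and Rosenberg, called the *KMR examples*. Dividing one of them only by the period of its ends gives a minimal planar domain in $\mathbb R^2\times\mathbb S^1$ with two limit ends. We prove that these are the only properly embedded minimal planar domains in $\mathbb R^2\times\mathbb S^1$ with more than one limit end. We assume no second period, no curvature bound and nothing about the shape of the ends. The proof carries over to this setting the method by which Meeks, Pérez and Ros characterized the Riemann minimal examples.

*Mathematics Subject Classification:* Primary 53A10, Secondary 53C42, 37K10.

*Key words and phrases:* Periodic minimal surface, limit end, Scherk type end, KdV potential, Darboux transformation, curvature estimates.

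## 1. Introduction.

The oldest periodic minimal surfaces are the helicoid and the surfaces found by Scherk in 1835. Modulo a suitable translation, each becomes a *planar domain* (a connected surface which embeds in the plane) in the flat manifold $\mathbb R^2\times\mathbb S^1$. In 1988, Karcher [K] generalized Scherk's singly periodic surface to the *saddle towers*. Their ends are of *Scherk type*, that is, asymptotic to flat half-cylinders. By work of Meeks and Rosenberg [MR2], Pérez and Ros [PR], and Pérez and Traizet [PT], helicoids and saddle towers are the only non-flat, properly embedded minimal planar domains of finite topology in $\mathbb R^2\times\mathbb S^1$.

Much less is known for infinite topology. Mazet, Rodríguez and Traizet [MRT] constructed saddle towers with infinitely many ends and one limit end, which in general have no further period. The known examples with two limit ends come from the three-parameter family of doubly periodic surfaces of Karcher [K] and of Meeks and Rosenberg [MR1]. The closest earlier result to ours is the following theorem of Pérez, Rodríguez and Traizet [PRT]:

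> *A properly embedded doubly periodic minimal surface whose quotient is a torus with finitely many parallel ends is a KMR example.*

To our knowledge, it has remained open whether the second period is forced by the presence of two limit ends. We prove that it is.

**Theorem 1.1.** *A properly embedded minimal planar domain in $\mathbb R^2\times\mathbb S^1$ with more than one limit end is the quotient of a KMR example by the period of its ends.*

**Theorem 1.2.** *A non-flat, properly embedded minimal planar domain in $\mathbb R^2\times\mathbb S^1$ either has exactly one limit end, or is a quotient of a helicoid, of a saddle tower of Scherk or Karcher, or of a KMR example.*

We do not classify the surfaces with exactly one limit end.

Theorem 1.1 is the singly periodic counterpart of the uniqueness of the Riemann minimal examples, due to Meeks, Pérez and Ros [MPR1], and we use their key idea. They turn the Gauss map into a potential for the Korteweg-de Vries (KdV) equation and deform it with a complex parameter. The heights of the ends then vary harmonically, which embeddedness permits only if the deformation is trivial. Related methods have been applied to minimal annuli in $\mathbb S^2\times\mathbb R$ [HKS] and to Serrin domains [CFM, HaM].

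We now describe the organization of the paper. Section 2 defines a space $\mathcal M$ of meromorphic functions on a cylinder which are Gauss maps of embedded minimal surfaces. Section 3 reduces Theorem 1.1 to the next statement.

**Assertion 1.3.** *If $g\in\mathcal M$ has infinitely many zeros and poles in total, then $g$ is an elliptic function.*

In Section 4 we prove that $\mathcal M$ is compact. This is the only place where Colding-Minicozzi theory enters. The curvature estimates of [MPR2] do not apply, since the lifts of our surfaces to $\mathbb R^3$ need not have finite genus.

Section 5 constructs the deformation. The potential of [MPR1] requires double zeros and poles of $g$, whereas here they are simple, so we use a different potential. In place of the KdV flow we use its discrete counterpart, the Darboux transformation. This gives a deformation parameterized by an entire recurrent Riemann surface. In Section 6, a Liouville theorem shows that the ends move rigidly, and Assertion 1.3 follows.

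## 2. Analytic description of the surfaces.

### 2.1. The space $\mathcal M$.

Let $T=(0,\pi,0)$ and $\mathcal N=\mathbb R^3/\mathbb ZT$. We call $x_3$ the height, so the circle factor is horizontal. Fix $\ell>0$ and let $\mathcal C=\mathbb C/i\ell\mathbb Z$. A meromorphic function $g\not\equiv0$ on $\mathcal C$ defines, away from its zeros and poles, a possibly multivalued minimal immersion with Gauss map $g$:
$$X_g=\operatorname{Re}\int\Big(\tfrac12\big(\tfrac1g-g\big),\ \tfrac i2\big(\tfrac1g+g\big),\ 1\Big)dz. \tag{2.1}$$
We write $X^*$ for the imaginary part of this integral. Its periods are the *fluxes*.

**Definition 2.1.** Given $F\in\mathbb R$, let $\mathcal M=\mathcal M(\ell,F)$ be the set of $g$ such that:

1. All poles of $g\,dz$ and of $dz/g$ are simple, with residues $\pm1$.
2. $X_g$ is single valued and injective as a map into $\mathcal N$.
3. $\frac12\operatorname{Re}\oint(g+1/g)\,dz=F$ along the circles $\operatorname{Re}z=\text{const}$.

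Each zero or pole of $g\in\mathcal M$ is a horizontal Scherk type end, with period $\pm T$ and flux $\pm\pi e_1$. We call it *left* if $x_1\to-\infty$ on it, and *right* otherwise. The left ends are the zeros with $g'=1$ and the poles with residue $-1$.

For a KMR example, $dz$ is the holomorphic differential of a torus on which $g$ has degree two. Its quotient by $T$ is a cylinder covering this torus, with a periodic set of punctures.

Let $M\subset\mathcal N$ be the surface of $g\in\mathcal M$, and let $\widetilde M\subset\mathbb R^3$ be its preimage. They have the following properties.

**(M1)** $M$ is proper. It separates $\mathcal N$, because a generic level curve is compact, so some circle generating $H_1(\mathcal N)$ misses $M$.

**(M2)** $\int_{M\cap\{a<x_3<b\}}|\nabla x_3|^2=\ell(b-a)$.

**(M3)** A closed curve in $M$ whose vertical flux is smaller than $\ell$ in absolute value is homologous to a sum of loops around ends. Its flux therefore lies in $\pi\mathbb Ze_1$. If the curve lifts to a closed curve in $\widetilde M$, the number of these loops is even and the flux lies in $2\pi\mathbb Ze_1$.

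**(M4)** The function $\Phi=X_2^*-(F/\ell)X_3^*$ is single valued on $M$, and $|\nabla\Phi|\le C$. By (2.1),
$$|d\Phi-dx_1|\le C|dz|\ \text{ where }|g|\le1,\qquad |d\Phi+dx_1|\le C|dz|\ \text{ where }|g|\ge1 .$$
Here $C$ depends only on $\ell$ and $F$.

### 2.2. Results used in the proofs.

Below, $B(p,r)$ is a Euclidean ball, $B_\Sigma(p,r)$ is an intrinsic ball, and $A$ is the second fundamental form.

**(B1)** [HM] Two disjoint, properly embedded minimal surfaces in $\mathbb R^3$ are parallel planes.

**(B2)** [CKMR, Theorem 3.1] On a connected, proper minimal surface with non-empty boundary in a half-space of $\mathbb R^3$, bounded harmonic functions are determined by their boundary values.

**(B3)** [MR3, MR4] A complete, connected, embedded minimal surface in $\mathbb R^3$ with positive injectivity radius is proper. A connected, properly embedded one with $|K|\le r^{-2}$ has an embedded open regular neighborhood of radius $r$.

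**(B4)** [CM1, Corollary 0.4] There are $c>1$ and $\epsilon>0$ with the following property. Let $\Sigma_1,\Sigma_2\subset B(0,cr)$ be disjoint embedded minimal surfaces with boundaries in $\partial B(0,cr)$, both meeting $B(0,\epsilon r)$, and let $\Sigma_1$ be a disk. Then $|A|\le1/r$ on the components of $\Sigma_1\cap B(0,r)$ which meet $B(0,\epsilon r)$.

**(B5)** [CM2, Proposition 1.1 and Theorem 0.5] There is $c>0$ with the following property. Let $B_\Sigma(p,2R)$ lie in the interior of an embedded minimal disk $\Sigma$. Then the component of $\Sigma\cap B(p,cR)$ through $p$ lies in $B_\Sigma(p,R)$. If moreover $|A|(p)>1/r$ with $r<R$, then $c\operatorname{dist}_\Sigma(p,q)\le|p-q|+r$ for $q\in B_\Sigma(p,R)$.

**(B6)** [CM1, Theorem 0.1] A sequence of embedded minimal disks with boundaries in $\partial B(0,R_n)$, $R_n\to\infty$, has a subsequence whose curvatures are locally bounded outside a Lipschitz curve.

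**(B7)** [MPR3, Theorem 1.1] Suppose a complete embedded minimal surface of genus zero in a homogeneously regular three-manifold has injectivity radius zero. Then dilations of pieces of it, with factors tending to infinity, converge to one of the following:

- a non-simply connected, properly embedded minimal planar domain in $\mathbb R^3$, with multiplicity one;
- a parking garage structure with two oppositely handed columns.

In both cases the dilated pieces contain closed curves whose fluxes converge to a non-zero vector. In the first case the limit is a catenoid or a Riemann example [MPR1, Theorem 1.2]. In the second, these curves are the connection loops between the columns [MPR2], [MPR1, Section 3.3]. The theorem is local, and we apply it to a sequence of surfaces by taking their disjoint union.

**(B8)** [LS] On a connected abelian covering of a recurrent Riemann surface, every bounded harmonic function is constant.

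## 3. Reduction of the proof of Theorem 1.1 to Assertion 1.3.

By [MR2], a properly embedded annular minimal end of finite total curvature in $\mathcal N$ is of Scherk, planar or helicoid-catenoid type. For the last two types we only need the following description. There is a plane $H$ transverse to $T$, with signed distance function $t$ and polar coordinates $(r,\theta)$, which we extend to $\mathcal N$ by projecting along $T$. The end is a finite covering of $\{r\ge r_1\}\subset H$, and $t-\psi$ is single valued and bounded on it, where $\psi=\alpha\theta+\beta\log r$.

**Lemma 3.1.** *A properly embedded minimal surface $M'\subset\mathcal N$ with compact boundary has finitely many ends in each of these cases:*

1. *After a rotation about the $x_2$-axis, $|x_3|\le C(1+|x_1|)$ on $M'$.*
2. *$M'$ is disjoint from an end of planar or helicoid-catenoid type.*

*Proof.* In case 1, the harmonic function $x_1$ is proper, so its flux through $\{x_1=\pm s\}$ is constant for large $s$. Hence $\int_{|x_1|\le R}|\nabla x_1|^2\le CR$. For a cutoff $\eta(x_1)$ vanishing near $\partial M'$ we have $\int\eta^2|\nabla x_3|^2\le4\int x_3^2|\nabla\eta|^2$, which gives the same bound for $|\nabla x_3|^2$. Since $|\nabla x_1|^2+|\nabla x_3|^2\ge1$, the area grows at most linearly. By monotonicity, each end contributes at least $cR$.

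In case 2 we adapt the superharmonic function of [CKMR]. Continue $t-\psi$ from the given end along the segments in direction $T$ which form its complement in $\{r\ge r_1\}$. This gives a bounded smooth function $f$ on $M'\cap\{r\ge r_1\}$, locally equal to $t-\psi$. In particular $|\nabla t|\le|\nabla f|+C/r$.

Any function $\varphi$ on $H$ satisfies $|\Delta_{M'}\varphi-\Delta_H\varphi|\le C|\nabla t|\,|D^2\varphi|$. Thus the proper function $h=\log r-f^2-r^{-1/2}$ satisfies, for large $r$,
$$\Delta h\le-2|\nabla f|^2+C|\nabla f|r^{-2}+Cr^{-3}-\tfrac14r^{-5/2}\le-|\nabla f|^2 .$$
The divergence theorem gives $\int|\nabla f|^2<\infty$ and $\int_{h\le s}|\nabla h|^2\le Cs$. As $|\nabla r|^2+|\nabla t|^2\ge c$, we have $r^{-2}\le C(|\nabla h|^2+|\nabla f|^2)$ for large $r$. Hence $\int_{r_1\le r\le R}r^{-2}\le C\log R$.

Over a disk in $\{r\ge r_1\}$, the function $t=f+\psi$ is single valued, so that part of $M'$ lifts isometrically to $\mathbb R^3$. By monotonicity, each end contributes at least $c\log R$ to the last integral. $\square$

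**Theorem 3.2.** *Let $M\subset\mathcal N$ be a properly embedded minimal planar domain with more than one limit end. After a rotation about the $x_2$-axis, $M$ is the surface of some $g\in\mathcal M(\ell,F)$, for suitable $\ell$ and $F$.*

*Proof.* By (B1), the preimage of $M$ in $\mathbb R^3$ is connected. As $M$ is orientable, $T$ preserves the two sides of this preimage. So $M$ separates $\mathcal N$ into closed regions $W_1,W_2$.

Fix two limit ends $e_\pm$. Let $\Gamma$ be a simple closed curve dividing $M$ into pieces $M_\pm$ which contain $e_\pm$. We use the standard barrier construction, as in [CHM]. In each $W_i$, the curve $\Gamma$ bounds a properly embedded least area surface $\Sigma_i$ homologous to $M_+$ modulo 2. It is two-sided and stable, so it has finite total curvature [FC], and therefore it is neither $M_+$ nor $M_-$. By the maximum principle, $\Sigma=\Sigma_1\cup\Sigma_2$ meets $M$ only along $\Gamma$, and it separates $M_+$ from $M_-$.

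By case 2 of Lemma 3.1, all ends of $\Sigma$ are of Scherk type. Outside a compact set they divide $\mathcal N$ into finitely many regions. Each lies within bounded distance of the product of a planar sector with $\mathbb S^1$, and the angles add up to $2\pi$. The ends $e_\pm$ have representatives in different regions. By case 1 of the lemma, both angles are at least $\pi$, so both equal $\pi$. After a rotation, $x_3$ is bounded below on $e_+$ and bounded above on $e_-$. The direction of these half-spaces does not depend on $\Gamma$, since a limit end cannot lie in a slab or in a wedge of angle less than $\pi$.

Let $e$ be any other end. Taking $\Gamma$ to separate $e_+$ from both $e$ and $e_-$, we find that $x_3$ is bounded above on $e$. Likewise it is bounded below. By Lemma 3.1, $e$ is isolated, hence annular.

On $e$ the harmonic function $x_1$ is proper. So $e$ is conformally a punctured disk, $\partial x_1$ has a simple pole there, and $x_3$ extends harmonically. The identity $\sum(\partial x_j)^2=0$ shows that $\partial x_2$ has a simple pole whose residue is $\pm i$ times that of $\partial x_1$. Hence the period of $e$ is not zero. It equals $\pm T$, since the curves $x_1=\text{const}$ on $e$ are simple closed curves in a cylinder.

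Adding all these ends to $M$ gives an open annulus. By (B2), applied to the preimages of representatives of $e_\pm$, this annulus is conformally $\mathbb C\setminus\{0\}$. At each puncture, $x_3$ is bounded on one side, and it is unbounded by Lemma 3.1. Thus $x_3=c\log|w|+c'$ with $c\ne0$. Equivalently, $x_3=\operatorname{Re}z$ on some cylinder $\mathcal C$. The Weierstrass representation of $M$ is then (2.1), and the residues found above give item 1 of Definition 2.1. $\square$

## 4. Curvature estimates for the surfaces in $\mathcal M$.

Throughout this section, $\ell$ and $F$ are fixed.

**Lemma 4.1.** *The surfaces in $\mathcal M$ have injectivity radius bounded below by a positive constant. Hence there is $r_0>0$ such that all components of $\widetilde M\cap B(x,r)$ are disks when $r\le r_0$.*

*Proof.* Otherwise (B7) gives closed curves with non-zero fluxes tending to zero, contrary to (M3). The second statement follows from (B5) and the convex hull property. $\square$

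### 4.1. Limits of surfaces in $\mathcal M$.

Let $M_n\subset\mathbb R^3$ be translated preimages of surfaces in $\mathcal M$. After passing to a subsequence, there are closed $T$-invariant sets $Z$ and $S$ as follows. The area of $M_n$ tends to infinity in every neighborhood of a point of $Z$, and is locally bounded off $Z$. The same holds for $\sup|A|$ and $S$. (For area blow-up sets in general, see [W].)

**Lemma 4.2.**

1. *$S\subset Z$. A subsequence converges smoothly in $\mathbb R^3\setminus Z$, with finite multiplicity, to a surface properly embedded in that set.*
2. *$Z$ is a union of horizontal planes.*
3. *If $y\in S$, $\delta$ is small and $n$ is large, any two points of $M_n\cap B(y,\delta)$ are at intrinsic distance at most $C\delta$.*
4. *Let $\Pi\subset Z$ be a horizontal plane, and let $p_n\in M_n$ converge to $x\in\Pi\setminus S$. Every compact path in $\Pi\setminus S$ starting at $x$ lifts, from $p_n$, to sheets of $M_n$ converging smoothly to $\Pi$. Such points $p_n$ exist with either limit normal $\pm e_3$.*
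5. *$\Pi\cap S$ is empty or is a single orbit $y+\mathbb ZT$.*

*Proof.* Item 1 follows from Lemma 4.1, because embedded minimal disks with an area bound satisfy interior curvature estimates [SS].

For item 2, suppose $0\notin Z$. Put $\varrho=(x_1^2+x_2^2)^{1/2}$, take cutoffs $\eta,\chi$ with values in $[0,1]$ and equal to 1 near 0, and set
$$I_n(s)=\int_{M_n}\eta(x_3)^2\chi(\varrho/s).$$
If $s_0$ and the support of $\eta$ are small, $I_n(s_0)$ is bounded. Apply the first variation formula to the field $\eta^2\chi(\varrho/s)\,(x_1,x_2,0)$. The horizontal part of the unit normal has length $|\nabla x_3|$. So for $s$ in a fixed interval $[s_0,s_1]$,
$$|sI_n'-2I_n|\le C\int|\nabla x_3|^2+C\int\eta\chi|\nabla x_3|\le C(1+I_n).$$
The integrals are over a fixed ball, and we used (M2). By Gronwall's inequality $I_n(s_1)$ is bounded, so $Z$ misses $\{x_3=0\}$.

For item 3, take $q_n\to y$ with $|A|(q_n)\to\infty$. By (B4), for small fixed $r$, only the component of $M_n\cap B(y,r)$ through $q_n$ comes close to $y$. Now apply (B5) at $q_n$.

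For item 4, note that near $x$ the surfaces $M_n$ consist of disjoint graphs of bounded curvature. Those which approach $x$ converge to one disk, and there are arbitrarily many of them since $x\in Z$. By (M2), this disk is horizontal. Adjacent graphs have opposite normals by (M1). Paths lift by continuation.

For item 5, first note that $\Pi\not\subset S$. Otherwise, dilating about a point of $\Pi$ by factors which tend slowly to infinity would give disks whose curvatures blow up along a whole plane, contrary to (B6).

Let $O$ be a component of $\Pi\setminus S$. Let $y,y'\in\partial O$ be the endpoints of a polygonal path with interior in $O$. Remove short pieces of the path at both ends and lift the rest to two sheets with opposite normals. Using item 3, join the lifts into a closed curve in $M_n$. Its flux is arbitrarily close to $\pm2e_3\times(y'-y)$, so $y'-y\in\mathbb ZT$ by (M3). Such endpoints are dense in $\partial O$. Hence $\partial O$ lies in one orbit, and $O=\Pi\setminus\partial O$. $\square$

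### 4.2. Large graphs are periodic.

Given $q\in\widetilde M$, let $\rho(q)$ be the largest radius of a horizontal disk, centered at the projection of $q$, over which a piece of $\widetilde M$ through $q$ is a graph $u$ with $|\nabla u|<1$. This function is continuous. If $0<\rho(q)<\infty$, the closure of the graph has a point of slope 1. We place the origin of the disk at its center.

Suppose $\rho(q)>\pi$. Since $\widetilde M$ is embedded and $T$-invariant, $u(\cdot+T)-u$ vanishes either identically or nowhere. We call $q$ a *periodic point* in the first case and a *spiral point* in the second. The type is constant along paths on which $\rho>\pi$.

**Lemma 4.3.** *There is $C$ such that, for every small $\varepsilon>0$, some $L>20$ has the following properties. Let $q$ be a spiral point with $\rho(q)\ge L$. Then:*

1. *$0<|\nabla u(0)|\le\varepsilon$, and $|\nabla u-\nabla u(0)|\le\varepsilon|\nabla u(0)|$ on the disk of radius 20.*
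2. *The first point $\hat q\in\widetilde M$ directly above $q$ lies on a graph $\hat u$ over the unit disk. This graph lies between $u$ and a translate of $u$ by $\pm T$, its normal points to the opposite side, and $|\nabla\hat u(0)|\le C|\nabla u(0)|$.*

*Proof.* Consider spiral points with $\rho\to\infty$. By Bernstein's theorem, their graphs subconverge to a plane. So they carry conformal coordinates on larger and larger disks, converging to a Euclidean coordinate of that plane.

As $u(\cdot+T)-u$ has a strict sign, each graph projects injectively to $M\subset\mathcal C$. Thus $z$ is univalent on it, and its image contains no disk of radius $\ell$. Koebe's theorems give $z'(0)\to0$ and $z'/z'(0)\to1$. This proves item 1.

One of the translates of the graph by $\pm T$ lies above it, at distance at most $C|\nabla u(0)|$. By (B4) and Lemma 4.1, the part of $\widetilde M$ between the two has bounded curvature. Hence it consists of almost horizontal graphs. Their normals alternate by (M1), so there is at least one. The gradient estimate for the positive difference $\hat u-u$ finishes the proof. $\square$

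**Lemma 4.4.** *Fix $L$ as in Lemma 4.3. For spiral points with $\rho(q)=L$, the distance in $M$ between the projections of $q$ and $\hat q$ is bounded uniformly over $\mathcal M$.*

*Proof.* Take a sequence of such points $q_n\in M_n$, translated to the origin. It suffices to bound the distance along a subsequence. We may assume that the graphs converge uniformly on the closed disk of radius $L$. If the limit graph meets a plane $\Pi\subset Z$ at an interior point, it lies in $\Pi$. Otherwise it would cross $\Pi\setminus S$ transversely, contrary to item 4 of Lemma 4.2.

*Case 1: $0\in Z$.* The limit graph lies in $\Pi=\{x_3=0\}$, so $\hat q_n\to0$. The points of slope 1 subconverge to some $y\in\Pi\cap S$, while $0\notin S$ by (B4). Lift a path in $\Pi\setminus S$ from $0$ to a point near $y$, starting at $q_n$ and at $\hat q_n$. Item 3 of Lemma 4.2 joins the two lifts.

*Case 2: $0\notin Z$.* Let $U$ be the component of $\mathbb R^3\setminus Z$ containing $0$. Let $K_1,K_2$ be the components of the limit surface in $U$ through $0$ and $\lim\hat q_n$.

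The surface $K_1$ is not a plane. If it were, the convergence would be smooth up to the boundary of the graphs, whose slopes are at most $\varepsilon$ at one point and 1 at another. The surface $K_2$ is not a horizontal plane. If it were, both $K_1$ and $K_1\pm T$ would lie strictly below it, contrary to item 2 of Lemma 4.3.

If $U=\mathbb R^3$, then $K_1=K_2$ by (B1). The multiplicity is one because a complete non-flat minimal surface is unstable, and the bound follows.

Suppose $U\ne\mathbb R^3$. Each $K_i$ accumulates on every boundary plane $\Pi$ of $U$. If not, the part of $K_i$ between $\Pi$ and a horizontal plane crossing $K_i$ would be proper in $\mathbb R^3$. By (B2), $x_3$ would be constant on it.

Some boundary plane contains a point $y\in S$. If not, $K_1$ would be complete with positive injectivity radius. It would then be proper by (B3), although it accumulates on $\partial U$.

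By items 4 and 5 of Lemma 4.2, both $K_1$ and $K_2$ come arbitrarily close to the orbit of $y$. Item 3 of that lemma gives the bound in the quotient. $\square$

**Proposition 4.5.** *There is $R_0$ such that $\rho\le R_0$ at every spiral point of every surface in $\mathcal M$.*

*Proof.* On the set of spiral points with $\rho\ge L$, define $D(q)=\Phi(q)-\Phi(\hat q)$. The normals at $q$ and $\hat q$ point to opposite sides. So (M4) and Lemma 4.3 give, along any path in this set,
$$|dD\mp2\,dx_1|\le C|dz|, \tag{4.1}$$
with a sign that is constant along the path. We take $\varepsilon$ so small that $C|dz|$ is at most the horizontal length element, and fix the corresponding $L$.

Suppose a spiral point has $\rho=R\ge2L$. Apply (4.1) along a segment of length $R/2$ in direction $e_1$. This gives a spiral point $q$ with $\rho(q)\ge L$ and $|D(q)|\ge R/5$. We may assume that no end has the height of $q$. Let $\gamma$ be the level curve of $x_3$ through $q$. It projects to a closed curve in $M$ with $\int|dz|=\ell$.

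While $\rho\ge L$, the curve $\gamma$ is almost straight at scale 20, by Lemma 4.3. Assign to each such point of $\gamma$ the next point at Euclidean distance $\pi$. These two points never have the same $x_1$-coordinate, since they would then differ by $\pm T$ and lie on the same graph. Hence this step always increases $x_1$ or always decreases it.

This has two consequences. First, $\rho>L$ cannot hold on all of $\gamma$, because $x_1$ has a maximum and a minimum there. Second, we can follow $\gamma$ from $q$ in the direction in which the term $\pm2x_1$ of (4.1) increases $|D|$, up to a bounded error.

Before going once around the closed curve, we reach a first point $k$ with $\rho(k)=L$. By (4.1), $|D(k)|\ge R/5-C(1+\ell)$. By Lemma 4.4 and (M4), $|D(k)|$ is uniformly bounded. Hence so is $R$. $\square$

### 4.3. Compactness.

**Theorem 4.6.**

1. *The surfaces in $\mathcal M$ have uniformly bounded curvature, and regular neighborhoods of a uniform radius.*
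2. *The heights of two ends on the same side differ by at least a positive constant. On each side, zeros and poles alternate in order of height.*
3. *$\mathcal M$ is compact for locally uniform convergence in the spherical metric.*

*Proof.* Suppose that $y\in S$ for some sequence $M_n$, and let $\Pi$ be the horizontal plane through $y$. By Lemma 4.2, the sheets converging to $\Pi$ extend as graphs over arbitrarily large disks on both sides of the line $y+\mathbb RT$. By Proposition 4.5, they are $T$-periodic on each side.

It follows that the boundary of the rectangle $y+[-1,1]\times[-\frac\pi2,\frac\pi2]$ has closed lifts. By homotopy in $\Pi\setminus S$, so does a small circle about $y$. Such a lift bounds a disk in $M_n$ by Lemma 4.1, and this disk is a graph by Radó's theorem. These graphs become flat near $y$, which contradicts item 3 of Lemma 4.2. Thus $S$ is always empty, and item 1 follows from (B3). Item 2 follows from item 1 and (M1).

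Since $|K|^{1/2}=4|gg'|(1+|g|^2)^{-2}$, the derivative $g'$ is uniformly bounded on $\{|g|=1\}$. If $\mathcal M$ were not normal, Zalcman's lemma would give a non-constant meromorphic function $G$ on $\mathbb C$ with $G'=0$ on $\{|G|=1\}$. This is impossible.

Suppose $g_n\to0$ locally uniformly; the case of $\infty$ is the same. As $g_n'=\pm1$ at zeros, a fixed band in $\mathcal C$ eventually contains no ends. Moreover $\rho\to\infty$ at the center of the band, so the graph there is periodic. It gives a loop of bounded length which is non-trivial in $\mathcal N$. Its $|dz|$-length tends to zero, so it is contractible in the band, a contradiction.

Any other limit satisfies item 1 of Definition 2.1 by Hurwitz's theorem. The period conditions pass to the limit. Injectivity does too, because of the uniform regular neighborhoods. $\square$

## 5. Holomorphic deformation of the Gauss map.

### 5.1. The Schrödinger potential.

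For $g\in\mathcal M$, put $E_\pm=\pm\frac12$ and
$$a=\frac{g'+1}{2g},\qquad m_\pm=-a\mp\frac g2,\qquad V=a^2-a'+\frac{g^2}4. \tag{5.1}$$
Direct computation gives
$$m_\pm'+m_\pm^2=V+E_\pm,\qquad g=m_--m_+ . \tag{5.2}$$
This substitution is a Miura map of the kind which relates the Calogero-Degasperis-Fokas equation to KdV. What matters here is that the period conditions at the ends are exactly the ones that make it regular.

Let $\zeta$ be the coordinate $z$ centered at the end under consideration.

- At a left zero, $m_\pm=-1/\zeta+O(\zeta)$.
- At a right zero, both $m_\pm$ are regular.
- At a left pole, $m_+$ has residue 1 and $m_-$ is regular.
- At a right pole, $m_-$ has residue 1 and $m_+$ is regular.

By (5.2), the poles of $V$ are exactly the left zeros, and at each of them
$$V=\frac2{\zeta^2}+b+O(\zeta^2) \tag{5.3}$$
for some constant $b$. There is no term in $\zeta^{-1}$ or in $\zeta$. The Frobenius method then shows that, for every $E\in\mathbb C$, all solutions of
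$$y''=(V+E)y \tag{5.4}$$
are meromorphic on $\mathbb C$ (compare [DG]). We write $m_\pm=y_\pm'/y_\pm$, where $y_\pm$ solves (5.4) for $E=E_\pm$.

Let $\Delta(E)$ be the trace of the translation by $i\ell$ on the solution space of (5.4). It is an entire function of $E$. For
$$P=(E,\mu),\qquad\mu^2-\Delta(E)\mu+1=0,\qquad\Delta(E)^2\ne4,\qquad E\ne E_\pm, \tag{5.5}$$
let $y_P$ be a solution with multiplier $\mu$. Then $m_P=y_P'/y_P$ is a meromorphic function on $\mathcal C$, and it depends holomorphically on $P$.

Take $E=-\lambda^2$ with $\lambda>0$ large. Consider a closed curve $z(s)=\sigma(s)+is$ which avoids the poles of $V$. Writing $y'/y=-i\lambda v$, equation (5.4) becomes
$$v_s=(i\sigma'-1)\lambda(v^2-1)+O(1/\lambda).$$
Any small disk about $v=1$ is forward invariant for large $\lambda$, so it contains a periodic solution. The corresponding multiplier has $|\mu|>1$.

These points $P$ form a ray, and we write $P\to\infty$ for divergence along it. Every regular point of $V$ lies on a curve as above. Therefore
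$$m_P/(-i\lambda)\to1\quad\text{locally uniformly off the poles of }V. \tag{5.6}$$

Let $\mathcal F$ be the component of the set (5.5) containing this ray. It is a finite covering of $\mathbb C$ minus a closed discrete set, so it is recurrent.

### 5.2. The Darboux transforms of $g$.

Given $P\in\mathcal F$, write $m=m_P$. Darboux's transformation $y\mapsto y'-my$ takes the solutions of (5.4) to the solutions for the potential $V_P=V-2m'$. Put
$$\tilde y_\pm=y_\pm(m_\pm-m),\qquad\tilde m_\pm=\frac{\tilde y_\pm'}{\tilde y_\pm}=-m+\frac{E-E_\pm}{m-m_\pm},$$
$$g_P=\tilde m_--\tilde m_+=\frac{Eg+m+a}{(m+a)^2-g^2/4}. \tag{5.7}$$
The functions $\tilde m_\pm$ satisfy (5.2) with $V_P$ in place of $V$. Subtracting these two equations gives
$$g_P'+g_P(\tilde m_++\tilde m_-)=-1. \tag{5.8}$$
Thus $g_P\not\equiv0$, and $g_P,\tilde m_\pm,V_P$ are related by (5.1).

**Lemma 5.1.**

1. *The forms $g_P\,dz$ and $dz/g_P$ have only simple poles, with integer residues.*
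2. *$X_{g_P}$ is single valued in $\mathcal N$, and $g_P$ has the same constant $F$ as $g$.*
3. *The function $Q=(g_P'/g_P)^2+g_P^2+g_P^{-2}$ has no residues.*

*Proof.* By (5.7) and (5.8), both $g_P$ and $1/g_P=-g_P'/g_P-\tilde m_+-\tilde m_-$ are logarithmic derivatives of meromorphic functions. This proves item 1.

The functions $\tilde y_\pm$ and $y_\pm$ have the same multipliers. Hence $\oint g\,dz$ and $\oint dz/g$ change only by elements of $2\pi i\mathbb Z$. In view of (2.1), this proves item 2.

By (5.1), $4V_P-Q$ is the derivative of a meromorphic function. Since $V_P=V-2m'$ has no residues, neither has $Q$. $\square$

### 5.3. The deformation preserves embeddedness.

We put $g_\infty=g$.

**Lemma 5.2.** *Let $g(\cdot+z_n)\to h\in\mathcal M$ and $P_n\to P\in\mathcal F\cup\{\infty\}$.*

1. *$g_{P_n}(\cdot+z_n)\to h_P$ locally uniformly outside a discrete set.*
2. *If $h_P\in\mathcal M$, this convergence holds on all of $\mathcal C$ in the spherical metric. Moreover, for large $n$, each zero or pole of $h_P$ is approached by exactly one zero or pole, with the same residue.*

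*Proof.* The translated potentials converge to that of $h$ away from the ends of $h$. So their monodromy matrices converge, and $h$ has the same function $\Delta$ as $g$. If $P\in\mathcal F$, the eigenvalues are distinct, so the eigenvectors converge and item 1 follows from (5.7). If $P=\infty$, the argument for (5.6) is uniform along the sequence, and (5.7) gives the limit $h$.

For item 2, consider a small circle on which the convergence is uniform and $h_P\ne0,\infty$. By Lemma 5.1,
$$\frac1{2\pi i}\oint zQ\,dz=\sum(1+k^2),$$
where $k\neq0$ runs over the residues of $g_{P_n}dz$ and $dz/g_{P_n}$ inside the translated circle. For $h_P$ this sum is $0$ or $2$, and it has the same value for large $n$. So the disk contains no zero or pole, or exactly one. The argument principle determines which kind it is. The maximum principle, applied to the function or to its reciprocal, gives the convergence inside. $\square$

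**Theorem 5.3.** *We have $g_P\in\mathcal M$ for every $P\in\mathcal F$. Given $P_0\in\mathcal F\cup\{\infty\}$ and a small $\delta>0$, for $P$ near $P_0$ the ends of $g_P$ correspond bijectively to those of $g_{P_0}$. Corresponding ends have the same type and are at distance less than $\delta$ in $\mathcal C$.*

*Proof.* The set of $P\in\mathcal F$ with $g_P\in\mathcal M$ is closed, by Theorem 4.6 and Lemma 5.2. As $\mathcal F$ is connected, it suffices to assume $g_{P_0}\in\mathcal M$ and prove both statements for $P$ near $P_0$, including the case $P_0=\infty$.

Let $P_n\to P_0$ and let $z_n\in\mathcal C$ be arbitrary. After passing to a subsequence, $g(\cdot+z_n)\to h\in\mathcal M$. The translates $g_{P_0}(\cdot+z_n)$ subconverge in $\mathcal M$, so $h_{P_0}\in\mathcal M$. By Lemma 5.2, both $g_{P_n}(\cdot+z_n)$ and $g_{P_0}(\cdot+z_n)$ converge to $h_{P_0}$, together with their ends. Since $z_n$ is arbitrary, the statement about the ends follows. In particular, all residues of $g_P\,dz$ and $dz/g_P$ are $\pm1$ for $P$ near $P_0$.

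It remains to prove injectivity. Suppose $X_{g_{P_n}}$ identifies two distinct points $z_n,z_n'$. They have the same height, so after translating by $z_n$ they subconverge to points $w,w'\in\mathcal C$.

If one of these is not an end of $h_{P_0}$, neither is the other, and $w=w'$ by embeddedness. This contradicts the smooth convergence to an immersion.

Otherwise, $w$ and $w'$ are ends on the same side and at the same height, so $w=w'$ by Theorem 4.6. Near an end, (2.1) shows that a suitable function $\exp(\pm2x_1\pm2ix_2)$ equals $\zeta$ times a smooth non-vanishing factor. After normalizing by constants, these functions converge in $C^1$ near $w$ to a local diffeomorphism. This again contradicts $z_n\ne z_n'$. $\square$

## 6. The proofs of Theorems 1.1 and 1.2.

Let $g\in\mathcal M$ have infinitely many ends. Replacing $g$ by $-g$ rotates the surface, so we may assume it has infinitely many left ends. By Theorem 4.6, there are infinitely many left zeros and left poles.

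There are also infinitely many right poles. Indeed, by compactness, every band of width 1 contains a circle $\operatorname{Re}z=\text{const}$ on which $|g|\le C$. The integrals of $g\,dz$ over these circles are bounded, while left and right poles have opposite residues.

### 6.1. The ends move rigidly.

**Proposition 6.1.** *For $P$ far along the ray, the left ends of $g_P$ are those of $g$ translated by one number $s=s(P)$. The right ends are translated by one number $s'=s'(P)$. Both numbers tend to zero as $P\to\infty$.*

*Proof.* By Theorems 4.6 and 5.3, the left ends of $g_P$ move continuously with $P$ and keep their order by height. They move holomorphically, since they are simple zeros or poles of a holomorphic family. Their monodromy preserves the order of an interval of $\mathbb Z$, so it acts by shifts.

Hence they become single valued functions $p_j(P)$, labeled by height, on an abelian covering of $\mathcal F$. The holomorphic functions
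$$\exp\big(-2\pi\,(p_{j+1}(P)-p_j(P))/\ell\big)$$
have modulus less than 1, so they are constant by (B8). Letting $P\to\infty$ along a lift of the ray shows that the differences $p_{j+1}-p_j$ are those of $g$. The same argument applies to the right ends. $\square$

### 6.2. The potential and the Gauss map are elliptic.

**Proposition 6.2.** *$V$ is an elliptic function of order two with respect to a lattice $\Lambda$ containing $i\ell$.*

*Proof.* By Proposition 6.1 and (5.3), the function $V_P(z+s)-V(z)$ is holomorphic on $\mathcal C$. It is bounded: along any sequence of translations, both terms subconverge outside a discrete set by Theorem 4.6, and the maximum principle applies. So it is constant. The constant is zero, because $V$ has no residues and $V_P-V=-2m'$ has zero integral around $\mathcal C$. Thus
$$V_P(z)=V(z-s). \tag{6.1}$$
Here $s\ne0$, since otherwise $m$, and hence $V$, would be constant.

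Let $a_j$ be the poles of $V$, with constants $b_j$ in (5.3). The residue of $m$ at $a_j$ is $-1$ or $2$. Residue 2 would give $V_P$ the leading term $6/\zeta^2$, contrary to (5.3) for $g_P$. The equation $m'+m^2=V+E$ now gives
$$m=-\frac1\zeta-(b_j+E)\zeta+O(\zeta^2).$$
Evaluating (6.1) at $a_j$, we obtain
$$V(a_j-s)=3b_j+2E. \tag{6.2}$$
As $P\to\infty$, (5.3) and (6.2) give $b_j=\lim(s^{-2}-E)$, which does not depend on $j$.

So by (6.2), the functions $V(a_j+\cdot)$ agree on a set accumulating at $0$, and they are identical. Every difference of two poles is therefore a period of $V$. These differences include numbers with non-zero real part. Hence $V$ is elliptic, with one double pole in each period cell. $\square$

*Proof of Assertion 1.3.* Let $c$ be a left pole of $g$. Then $V$ is regular at $c$, $y_+(c)=0$, and (5.2) gives
$$m_+=\frac1\zeta+\frac{V(c)+E_+}3\,\zeta+O(\zeta^2).$$
By (5.6), $m$ is holomorphic on a fixed neighborhood of $c$ when $P$ is far along the ray. The point $c+s$ is a left pole of $g_P$, so $\tilde y_+=y_+'-my_+$ vanishes there. This forces $s\ne0$ and $m(c+s)=m_+(c+s)$.

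We also have $m^2=\frac12(V+V_P)+E$, and $V_P\to V$ near $c$. Therefore
$$\frac1{s^2}+\frac23\big(V(c)+E_+\big)=V(c)+E+o(1)\qquad\text{as }P\to\infty. \tag{6.3}$$
Since $s$ does not depend on $c$, the function $V$ takes the same value at all left poles.

As $V$ has order two, there are two left poles of different heights whose difference $\omega_+$ lies in $\Lambda$. The solutions $y_+(z)$ and $y_+(z+\omega_+)$ of the same equation have a common zero at a regular point. So they are proportional, and $m_+$ has period $\omega_+$.

The same argument, with the right poles, $s'$ and $E_-$, shows that $m_-$ has a period $\omega_-\in\Lambda$ with $\operatorname{Re}\omega_-\ne0$. The group $\Lambda/i\ell\mathbb Z$ has rank one, so $\omega_+$ and $\omega_-$ have a common multiple $\omega$, modulo $i\ell\mathbb Z$, with $\operatorname{Re}\omega\ne0$. Then $g=m_--m_+$ has the independent periods $i\ell$ and $\omega$. $\square$

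*Proof of Theorem 1.1.* After a homothety, the surface lies in $\mathcal N$. By Theorem 3.2 and Assertion 1.3, it is given by (2.1) with $g$ elliptic, with periods $i\ell$ and $\omega$. Hence $X_g(z+\omega)=X_g(z)+v$ for a vector $v$ with $v_3=\operatorname{Re}\omega\ne0$.

The preimage of the surface in $\mathbb R^3$ is thus invariant under the lattice generated by $T$ and $v$. Its quotient is a properly embedded torus with finitely many ends, all of them horizontal. By the theorem of [PRT] stated in the introduction, it is a KMR example, and $T$ is the period of its ends. $\square$

*Proof of Theorem 1.2.* A planar domain without limit ends has finite topology, and is covered by [MR2, PR, PT]. The case of more than one limit end is Theorem 1.1. $\square$
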